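# Critical dimension for the frequentist coverage of Bayesian credible sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Bernstein–von Mises theorem is the usual reason for reading a credible set as a confidence set. With $p$ parameters and $n$ observations, its total variation form needs $p\ll n^{1/2}$, and the chi-square approximation of the likelihood ratio needs $p\ll n^{2/3}$. We show that credible sets remain valid after both approximations have failed. In regular canonical exponential families with a flat or weak Gaussian prior, the highest posterior density set has its nominal coverage for $p\ll n^{4/5}$. The exponent is sharp: we find the limiting coverage at this scale, and beyond it the coverage can tend to zero. The proof rests on a reflection principle. To every order in $p/n$, the sampling mean of the log-likelihood ratio is determined by the tempered posterior, continued to temperature $-1$. Extrapolation from finitely many tempered posteriors then gives sets with nominal coverage for $p\le n^{1-\delta}$, for any fixed $\delta>0$. The bounds hold for finite samples and allow discrete data. Up to logarithms, the same thresholds hold for log-density estimation and generalized regression with splines.

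*AMS 2010 Subject Classification:* Primary 62F15. Secondary 62F25, 62E17.

## 1 Introduction

The Bernstein–von Mises (BvM) theorem says that one normal law describes both the posterior and the sampling error of the maximum likelihood estimator. Its main use is to turn credible sets into confidence sets. Spokoiny and Panov (2019) separate three questions about a posterior in high dimension:

- where it concentrates;
- how well a Gaussian measure approximates it;
- whether its credible sets cover the true parameter with the stated probability.

For $p$ effective parameters and $n$ observations, they answer the last two when $p^3\ll n$; see also Ghosal (2000). Katsevich (2023b) and Katsevich and Spokoiny (2025) extend the Gaussian approximation to $p^2\ll n$. In total variation, this range cannot be enlarged in general (Katsevich, 2023a). Katsevich and Katsevich (2026) go further and expand Laplace integrals to all orders in $p/n$, but they do not study coverage. On the frequentist side, the chi-square approximation of Wilks holds for $p\ll n^{2/3}$ and in general no further; see Portnoy (1988) and Chardon, Pathak and Zhivotovskiy (2026). Yano and Kato (2020) treat the different problem of credible rectangles in linear regression.

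The usual proof of coverage compares the posterior and the sampling distribution with a common Gaussian limit, so it stops when that limit fails. This paper compares them with each other.

Let $V(\theta)$ be the drop of the log posterior density from its maximum. The highest posterior density (HPD) set is a sublevel set of $V$. Its coverage is correct if the posterior law of $V$ agrees with the sampling law of $V(\theta^*)$ at the true parameter $\theta^*$. For large $p\ll n$, both laws are nearly normal with variance $p/2$. We prove that their means have the asymptotic expansions

$$
\frac p2+B_1+B_2+B_3+\cdots
\qquad\text{and}\qquad
\frac p2+\mathbb E\,(B_1-B_2+B_3-\cdots),
$$

with the same coefficients $B_k$, of order $p^{k+1}/n^k$. The term $B_1$ destroys the Wilks approximation at $p\asymp n^{2/3}$, but it cancels from the coverage. The first discrepancy is $2B_2$, and it reaches the scale $\sqrt p$ at $p\asymp n^{4/5}$.

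The main contributions are:

- a finite sample formula for the coverage of the HPD set, which gives validity for $p\ll n^{4/5}$;
- examples, including Poisson regression, in which this exponent is exact;
- the reflection principle behind the alternating signs, proved to all orders;
- a correction computed from $m$ tempered posteriors, valid for $p\ll n^{(2m+2)/(2m+3)}$, with each of these exponents sharp.

Several ideas have precedents. In fixed dimension, the cancellation of $B_1$ belongs to the theory of Bayesian Bartlett corrections and matching priors; see Bickel and Ghosh (1990), Severini (1991) and Ghosh and Mukerjee (1993). He, Meng, Zeng and Xu (2021) find the exponent $4/5$ for Bartlett-corrected tests in Gaussian models. Extrapolation to the value $-1$ is familiar from the SIMEX method of Cook and Stefanski (1994), and iterated bias reduction in high dimension from Koltchinskii (2022). Our expansion of the posterior is close in purpose to that of Katsevich and Katsevich (2026). We derive it by integration by parts and allow a general norm, which is needed for local bases.

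The results concern correctly specified canonical exponential families. Regression with a dense random design does not satisfy our conditions and is not covered.

Section 2 gives the conditions and the main results. Section 3 treats log-density estimation and generalized regression, and shows that the thresholds are sharp. Appendix A contains the tools and Appendix B the proofs.

## 2 Coverage beyond the BvM theorem

Below, $|\cdot|$ is the Euclidean norm and $\langle\cdot,\cdot\rangle$ is the scalar product, extended bilinearly to $\mathbb C^p$. The vector $\gamma$ is standard normal in $\mathbb R^p$ and independent of the data. We write $\Phi$ for the standard normal distribution function and $z_\alpha=\Phi^{-1}(1-\alpha)$.

The data follow a canonical exponential family with true parameter $\theta^*$ and log-likelihood

$$
L(\theta)=\langle S,\theta\rangle-\phi(\theta),\qquad\theta\in\mathbb R^p .
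$$

Here $\phi=+\infty$ outside the natural parameter set. The prior is $\mathcal N(0,G^{-2})$ with $G$ symmetric, and $G=0$ means the flat prior. Put

$$
L_G(\theta)=L(\theta)-\tfrac12|G\theta|^2,\quad
\phi_G(\theta)=\phi(\theta)+\tfrac12|G\theta|^2,\quad
F=\nabla^2\phi(\theta^*)>0,\quad D^2=F+G^2 .
$$

Let $\tilde\theta_G$ maximize $L_G$, and define the *excess*

$$
V(\theta)=L_G(\tilde\theta_G)-L_G(\theta).
$$

For $T>0$, the *tempered posterior* $\mathbb P_T$ has density proportional to $e^{-V/T}$. Thus $\mathbb P_1$ is the posterior. The HPD set of level $1-\alpha$ is

$$
\mathcal C=\{\theta:V(\theta)\le r_\alpha\},\qquad \mathbb P_1(\mathcal C)=1-\alpha .
$$

We study $\mathcal C$ as one member of a family of sets. Define

$$
b(T)=\frac{\mathbb E_TV}{T},\qquad b(0)=\frac p2,\qquad
\hat b_m=\sum_{j=0}^m(-1)^j\binom{m+1}{j+1}\,b(j).
$$

The number $\hat b_m$ is the value at $T=-1$ of the polynomial of degree at most $m$ that interpolates $b$ at $0,1,\dots,m$. Set

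$$
\mathcal C_m=\bigl\{\theta:V(\theta)\le r_\alpha+p-b(1)-\hat b_m\bigr\},\qquad m\ge0. \tag{2.1}
$$

Since $\hat b_1=p-b(1)$, **the set $\mathcal C_1$ is the ordinary credible set $\mathcal C$**. The set $\mathcal C_2$ lowers its threshold by $b(2)-2b(1)+b(0)$. By Proposition 2.1 below, $\mathcal C_0$ is asymptotically the Wilks set with a chi-square threshold. If $\tilde\theta_G$ or the posterior does not exist, the sets may be defined arbitrarily.

### 2.1 Conditions

Let $\lambda_1,\dots,\lambda_N$ span $\mathbb R^p$, and consider the norm $\|\theta\|_\infty=\max_j|\langle\lambda_j,\theta\rangle|$ on $\mathbb C^p$. In the examples it is equivalent either to a Euclidean norm or to the supremum norm of the fitted function.

**(ϕ)** *The function $\phi$ is finite on the real points of the ball $\{\theta\in\mathbb C^p:\|\theta-\theta^*\|_\infty<1\}$ and extends holomorphically to this ball. On it,*

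$$
\bigl\|D^{-2}\{\nabla\phi_G(\theta)-\nabla\phi_G(\theta^*)\}\bigr\|_\infty\le A .
$$

**(D)** *For some $\varkappa>0$ and $n\ge3$,*

$$
\max_j|D^{-1}\lambda_j|\le\varkappa,\qquad |D\theta|^2\le n\|\theta\|_\infty^2\quad\text{for all }\theta\in\mathbb C^p .
$$

In the examples, $n$ is the sample size up to a constant factor. Constants $c,C$ and the symbols $\lesssim$ and $O(\cdot)$ depend only on $A$, on $\alpha$, and on the fixed order of the expansion. All bounds are therefore uniform in the model and in $\theta^*$.

### 2.2 Effective dimension and error terms

The size of the nonlinearity is measured by

$$
\eta=\varkappa\sqrt{\log(nN)},\qquad \varepsilon=\eta^2\sqrt{n/p}.
$$

In the examples, both are of order $\sqrt{p/n}$ up to logarithms. The prior enters through

$$
t_G=\operatorname{tr}(D^{-2}G^2),\qquad g=D^{-1}G^2\theta^* .
$$

Thus $t_G$ is the gap between $p$ and the effective dimension $\operatorname{tr}(D^{-2}F)$, and $g$ is the standardized bias. Both vanish for the flat prior. Put

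$$
\omega=\varepsilon(1+|g|)+\frac{1+t_G+|g|^2}{\sqrt p}.
$$

Finally, define

$$
\xi=D^{-1}(S-\mathbb ES+G\gamma),\qquad
\Delta=\sup_t\bigl|\mathbb P(|\xi|^2\le t)-\mathbb P(\chi^2_p\le t)\bigr| .
$$

The vector $\xi$ has identity covariance, and for $G=0$ it is the normalized score.

For independent observations, $\Delta$ is small whenever $p\ll n$. Indeed, suppose that $\xi$ is a sum of independent centered vectors $\xi_i$, and let $\mu_l=\sum_i\mathbb E|\xi_i|^l$. Theorem 3.2 of Fang and Koike (2024), with identity covariance and $p\ge2$, states that

$$
\Delta\lesssim p^{-3/8}(\sqrt p\,\mu_4+\mu_3)^{1/4}+p^{-1/3}(\mu_3+\mu_4)^{1/3}.
$$

Since $\mu_3\le\sqrt{p\mu_4}$, this gives

$$
\Delta\lesssim(\mu_4/p)^{1/8}. \tag{2.2}
$$

The Gaussian term in $\xi$ can be split into many small summands, so it need not be counted in $\mu_4$.

### 2.3 Properties of the posterior

Let $x=D^{-1}\nabla L_G(\theta^*)$. For a sufficiently small constant $c_0$, define the event

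$$
\Omega=\{\|D^{-1}x\|_\infty\le c_0\}.
$$

If $\omega\le c$, then $\mathbb P(\Omega)\ge1-2n^{-2}$ by Lemma A.1. Section A.2 constructs deterministic functions $B_l(x)$, defined for $\|D^{-1}x\|_\infty\le c_0$, with

$$
B_0\equiv p/2,\qquad |B_l|\lesssim p\,\eta^{2l}. \tag{2.3}
$$

**Proposition 2.1.** *Assume (ϕ), (D) and $\varepsilon\le c$. Fix $k\ge1$. On $\Omega$, the estimator $\tilde\theta_G$ and the tempered posteriors exist, and*

$$
b(T)=\sum_{l=0}^kT^lB_l(x)+O(p\,\eta^{2k+2}),\qquad T=0,1,\dots,k, \tag{2.4}
$$

$$
\sup_t\Bigl|\mathbb P_1\Bigl(\frac{V-b(1)}{\sqrt{p/2}}\le t\Bigr)-\Phi(t)\Bigr|\lesssim\varepsilon+p^{-1/2}. \tag{2.5}
$$

### 2.4 The reflection principle

The next result says that the sampling mean of the log-likelihood ratio equals the sampling mean of "$p-b(-1)$", to every order.

**Theorem 2.2.** *Assume (ϕ), (D), $\varepsilon\le c$ and $G=0$. For every fixed $m\ge1$,*

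$$
\mathbb E\bigl[\{V(\theta^*)+\hat b_m\}\,\mathbf 1_\Omega\bigr]=p+O(p\,\eta^{2m+2}).
$$

*Remark 2.1.* Here is a heuristic explanation. If $S$ has a density, Laplace inversion writes its base density as an integral of $e^{-L(\theta)}$ along imaginary directions. Formally, this is the normalizing constant of the posterior at temperature $-1$. The same integral underlies the classical formula for unbiased estimators of Washio, Morimoto and Ikeda (1956). Our proof is different and does not need a density.

### 2.5 Frequentist coverage

Write $\beta_l=B_l(0)$. These numbers depend only on the derivatives of $\phi_G$ at $\theta^*$.

**Theorem 2.3.** *Assume (ϕ) and (D). Fix $m\ge0$ and $\alpha\in(0,1)$. There is a number*

$$
s=(-1)^{m+1}(m+1)!\,\sqrt{2/p}\;\beta_{m+1}+O(\sqrt p\,\eta^{2m+4})
$$

*such that*

$$
\bigl|\mathbb P(\theta^*\in\mathcal C_m)-\Phi(z_\alpha+s)\bigr|\lesssim\omega^{2/3}+\Delta .
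$$

Combining this with (2.3) gives the main bounds.

**Corollary 2.4.** *Under (ϕ) and (D), the ordinary credible set satisfies*

$$
\bigl|\mathbb P(\theta^*\in\mathcal C)-(1-\alpha)\bigr|\lesssim\sqrt p\,\eta^4+\omega^{2/3}+\Delta .
$$

*For $\mathcal C_m$, the same bound holds with $\sqrt p\,\eta^{2m+2}$ in place of $\sqrt p\,\eta^4$.*

*Remark 2.2.* Suppose that $\eta^2\asymp p/n$ and that the prior is weak. The leading term is then $p^{5/2}/n^2$ for the credible set, against $p^{3/2}/n$ for the Wilks set. The remainder $\omega^{2/3}+\Delta$ tends to zero throughout the range $1\ll p\ll n$. We do not claim that its order is optimal.

*Remark 2.3.* Some restriction on the prior is necessary. In the Gaussian shift model with $\theta^*=0$, the variable $2V(\theta^*)$ has mean $p-t_G$ and variance at most $2p$, while $2r_\alpha$ is a quantile of $\chi_p^2$. So the coverage tends to one if $t_G\gg\sqrt p$.

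## 3 Examples

In this section, $n$ is the sample size and $2\le p\le n$. Constants may also depend on those in the stated conditions.

### 3.1 Log-density estimation

Let $X_1,\dots,X_n$ be i.i.d. with density proportional to $\exp\langle\Psi(\cdot),\theta^*\rangle$ with respect to a measure $\mu$. Put $\bar\Psi=\Psi-\mathbb E\Psi(X_1)$. We consider two alternative conditions.

**(Ψu)** *If $\operatorname{Var}\langle\Psi(X_1),u\rangle\le1$, then $\mathbb E\exp\{|\langle\bar\Psi(X_1),u\rangle|/C_\Psi\}\le2$.*

**(Spl)** *The constant function and the coordinates of $\Psi$ form a basis of the tensor product splines of a fixed order on a uniform grid in $[0,1]^d$, with $d$ fixed. The true Lebesgue density is bounded above and away from zero.*

Condition (Ψu) is the exponential moment version of the moment comparison assumed by Spokoiny and Panov (2019). Condition (Spl) covers local bases, for which that comparison fails. It includes histograms.

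### 3.2 Generalized regression

Let the $Y_i$ be independent, from a one-parameter canonical exponential family with cumulant function $h$ and parameters $\langle\Psi_i,\theta^*\rangle$. Then $\phi(\theta)=\sum_ih(\langle\Psi_i,\theta\rangle)$. Logistic and Poisson regression are examples.

**(Λ)** *The values $\langle\Psi_i,\theta^*\rangle$ lie in a fixed compact interval in the interior of the domain of $h$, and*

$$
\max_i\,\langle\Psi_i,F^{-1}\Psi_i\rangle\lesssim p/n,\qquad
\max_j\sum_i|\langle\Psi_j,F^{-1}\Psi_i\rangle|\lesssim1 .
$$

The last two bounds concern the leverages and the Lebesgue constant of the design. They hold for the splines of (Spl) if each cell contains $O(n/p)$ design points and the empirical $L^2$ norm is uniformly equivalent to the Lebesgue one on the spline space. This is shown in the proof of the next theorem.

**Theorem 3.1.** *Assume (Ψu), (Spl) or (Λ), and let $G^2\le c\,p^{-1/2}F$. Then (ϕ) and (D) hold with $A\lesssim1$ and $\Delta\lesssim(p/n)^{1/8}$. Moreover,*

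$$
\eta^2\lesssim\frac{p+\log n}{n}\ \text{ under (Ψu)},\qquad
\eta^2\lesssim\frac{p\log n}{n}\ \text{ under (Spl) or (Λ)}.
$$

*Put $\bar n=n$ in the first case and $\bar n=n/\log n$ in the other two. If $p\to\infty$ and $t_G+|g|^2=O(1)$, then*

$$
\mathbb P(\theta^*\in\mathcal C)\to1-\alpha\quad\text{for }p=o(\bar n^{4/5}),
$$

$$
\mathbb P(\theta^*\in\mathcal C_m)\to1-\alpha\quad\text{for }p=o\bigl(\bar n^{(2m+2)/(2m+3)}\bigr).
$$

The conditions on the prior hold for $G=0$. They also hold for the prior $\mathcal N(0,I)$ when $F\ge cnI$ and $|\theta^*|^2\lesssim n$.

### 3.3 Sharpness of the thresholds

In the log-density model, let $\Psi$ be the identity map of $\mathbb R^p$. Let $\mu$ be the law of $\sqrt W\gamma$, where $W\ge0$ is independent of $\gamma$. We call this the *scale mixture model*. It satisfies (Ψu) at $\theta^*=0$ for both choices of $W$ below.

**Theorem 3.2.** *Let $G=0$, $\theta^*=0$, $p\to\infty$, and $p\le n^{1-\delta}$ for a fixed $\delta>0$.*

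*(i) In the scale mixture model, let $W$ be Poisson with mean one. Put $k=m+1$. If $p^{k+1/2}/n^k\to\tau\in[0,\infty]$, then*

$$
\mathbb P(\theta^*\in\mathcal C_m)\to\Phi\Bigl(z_\alpha+\frac{k^k\,\tau}{(k+1)\,2^{k+1/2}}\Bigr).
$$

*(ii) In the scale mixture model, let $4W-3$ be Poisson with mean one. If $p^{5/2}/n^2\to\tau\in[0,\infty]$, then*

$$
\mathbb P(\theta^*\in\mathcal C)\to\Phi\Bigl(z_\alpha-\frac{\tau}{384\cdot2^{5/2}}\Bigr).
$$

*(iii) In Poisson regression, let each signed coordinate vector $\pm e_j$ occur $n/(2p)$ times among the $\Psi_i$. If $p^{5/2}/n^2\to\tau\in[0,\infty]$, then*

$$
\mathbb P(\theta^*\in\mathcal C)\to\Phi\bigl(z_\alpha+\sqrt2\,\tau/4\bigr).
$$

In the model of (i), the Wilks set has limiting coverage one for $n^{2/3}\ll p\ll n^{4/5}$, while the credible set has exactly its nominal coverage in the limit. In the model of (ii), the coverage of the credible set tends to zero once $p\gg n^{4/5}$.

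## Appendix A. Tools

### A.1 Standardization and the score

Put $u=D(\theta-\theta^*)$, $a_j=D^{-1}\lambda_j$ and $\|u\|=\max_j|\langle a_j,u\rangle|$. Define

$$
K(u)=\phi_G(\theta)-\phi_G(\theta^*)-\langle\nabla\phi_G(\theta^*),\theta-\theta^*\rangle .
$$

Then $L_G(\theta)-L_G(\theta^*)=\langle x,u\rangle-K(u)$, and $\Omega=\{\|x\|\le c_0\}$. With $\xi_0=D^{-1}(S-\mathbb ES)$ and $\zeta=D^{-1}G\gamma$, we have

$$
x=\xi_0-g,\qquad \xi=\xi_0+\zeta,\qquad \log\mathbb Ee^{\langle u,\xi\rangle}=K(u).
$$

The function $K$ is convex on $\mathbb R^p$, with $K(0)=0$, $\nabla K(0)=0$ and $\nabla^2K(0)=I$. Condition (ϕ) says that $\|\nabla K\|\le A$ on the complex unit ball. Condition (D) gives

$$
\|u\|\le\varkappa|u|,\qquad |\langle u,u'\rangle|\le|u||u'|\le n\|u\|\|u'\|. \tag{A.1}
$$

In particular, $n^{-1}\le\varkappa^2\le\eta^2$. A union bound gives $\mathbb E\|\gamma\|^l\lesssim\eta^l$ for each fixed $l$. Hence $p=\mathbb E|\gamma|^2\lesssim n\eta^2$, and so $\eta\lesssim\varepsilon$.

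From now on $\varepsilon$ is small, so that

$$
p\le n,\qquad n\eta^4=p\varepsilon^2\le p. \tag{A.2}
$$

A quantity is *negligible* if, for any prescribed $M$, it is $O(n^{-M})$ once $\varepsilon$ is below a constant depending also on $M$. Since $n^{-1}\le\eta^2$, negligible terms are absorbed by all our error terms, even after multiplication by a fixed power of $n$.

On $\mathbb C^{2p}$ we use the maximum of the norms of the two components. Matrices carry the induced norm. For a real symmetric matrix, this norm dominates the spectral norm.

We use *Cauchy's estimates* in the following form. If a holomorphic map is bounded by $M$ on a ball of radius $r$, then on the ball of radius $r/2$ its $l$-th derivative has multilinear norm at most $C_lMr^{-l}$. This holds for any norms, and $C_l$ does not depend on the dimension.

For a scalar function $f$, we write $[f]\lesssim M$ if $f$ is holomorphic on a ball of radius at least $c$ about zero and $\|\nabla f\|\le CM$ there. Each step below may shrink the ball by a constant factor. The number of steps depends only on the order of the expansion.

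Let $f_l$ be the homogeneous Taylor term of degree $l$ at zero, and put $\mathsf T_df=\sum_{l\le d}f_l$. If $[f]\lesssim M$, then Cauchy's estimates and (A.1) give

$$
\|\nabla f_l(w)\|\lesssim M\|w\|^{l-1},\qquad |f(w)-\mathsf T_df(w)|\lesssim nM\|w\|^{d+1}. \tag{A.3}
$$

The first bound holds for all $w$, and the second for $\|w\|\le c$.

Choose $r_0=r_0(A)\le1/8$ so that $\|\nabla^2K(u)-I\|\le1/2$ for $\|u\|\le4r_0$. At real points of this ball,

$$
\tfrac12I\le\nabla^2K\le\tfrac32I. \tag{A.4}
$$

For $\|x\|<r_0$, the contraction principle gives a holomorphic solution $U(x)$ of $\nabla K(U(x))=x$. It is real for real $x$, and it satisfies $\|U(x)\|\le2\|x\|$ and $U(x)=x+O(\|x\|^2)$. Put

$$
K^*(x)=\langle x,U(x)\rangle-K(U(x)),\qquad V(x,u)=K(u)-\langle x,u\rangle+K^*(x).
$$

Then $\nabla K^*=U$, so the Jacobian $\nabla U$ is symmetric. Its norm is at most $2$. For real $x$, the point $U(x)$ corresponds to $\tilde\theta_G$, and $V(x,u)$ is the excess. In particular, $V(\theta^*)=K^*(x)$. Since $\nabla V=(U(x)-u,\ \nabla K(u)-x)$, we have $[V]\lesssim1$.

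**Lemma A.1.** *Each $Y\in\{\xi,\xi_0,\zeta\}$ satisfies $\mathbb P(\|Y\|>s\eta)\le2n^{1-s}$ for $s\ge2$. Consequently, $\mathbb E\|Y\|^l\lesssim\eta^l$ for each fixed $l$. Also, $\|g\|\lesssim\omega$.*

*Proof.* The function $K$ is the sum of the nonnegative cumulant generating functions of $\xi_0$ and $\zeta$. Take $t=\eta/\varkappa^2$. Then $\|ta_j\|\le\eta$, so (A.4) gives $K(\pm ta_j)\le t^2\varkappa^2=\log(nN)$. Chernoff's bound and a union bound give the tail $2N(nN)^{1-s}\le2n^{1-s}$. Finally, $\|g\|\le\varkappa|g|\lesssim\varepsilon|g|$. ∎

### A.2 An operator that generates the expansion

For a function $f(x,u)$, put $f^\circ(x)=f(x,U(x))$ and $u_s=(1-s)U(x)+su$. Define

$$
H=\int_0^1\nabla^2K(u_s)\,ds,\qquad
v_f=H^{-1}\int_0^1\nabla_uf(x,u_s)\,ds,\qquad
\mathcal Af=\operatorname{div}_uv_f .
$$

The matrix $H$ is symmetric, and $\nabla K(u)-x=H(u-U(x))$. Therefore

$$
f=f^\circ+\langle\nabla K(u)-x,\ v_f\rangle . \tag{A.5}
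$$

**Lemma A.2.** *If $[f]\lesssim M$, then on a ball of constant radius*

$$
[f^\circ]\lesssim M,\qquad \|v_f\|\lesssim M,\qquad |\mathcal Af|\lesssim pM,\qquad [\mathcal Af]\lesssim\eta^2M .
$$

*Proof.* The transposed Jacobian of the map $(x,u)\mapsto(x,u_s)$ has blocks $I$, $(1-s)\nabla U$ and $sI$. It is therefore bounded, and composition with this map preserves bounds on $[\,\cdot\,]$. This gives the first claim.

The second claim follows from $\|H^{-1}\|\le2$. By Cauchy's estimates, the Jacobian of $v_f$ in $u$ then has norm $O(M)$. Each of its $p$ eigenvalues is $O(M)$, which gives the third claim.

Fix a vector $h$ and a point $w=(x,u)$. Freeze $h'=H(w)^{-1}h$ and $v'=v_f(w)$. At $w$, the gradient of $\langle h,v_f\rangle$ equals the gradient of

$$
\int_0^1\bigl\{(\partial_{(0,h')}f)(x,u_s)-(\partial_{h'}\partial_{v'}K)(u_s)\bigr\}\,ds .
$$

Cauchy's estimates applied to $\nabla f$ and $\nabla K$ now give $[\langle h,v_f\rangle]\lesssim M\|h\|$. Finally,

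$$
\operatorname{div}_uv_f=\mathbb E\,\partial_{(0,\gamma)}\langle\gamma,v_f\rangle .
$$

One more use of Cauchy's estimates gives $[\mathcal Af]\lesssim M\,\mathbb E\|\gamma\|^2\lesssim M\eta^2$. ∎

Define $B_l=(\mathcal A^{l+1}V)^\circ$. Near $u=U(x)$, the field $v_V$ equals $\frac12(u-U(x))$ to first order, so $B_0\equiv p/2$. By Lemma A.2,

$$
[\mathcal A^lV]\lesssim\eta^{2l},\qquad |\mathcal A^{l+1}V|\lesssim p\,\eta^{2l},\qquad [B_l]\lesssim\eta^{2l+2}. \tag{A.6}
$$

This proves (2.3).

### A.3 Localization of the tempered posterior

We use two classical facts.

- If a probability density on a convex set is proportional to $e^{-W}$ with $\nabla^2W\ge\sigma^{-2}I$, then $\operatorname{Var}f\le\sigma^2\,\mathbb E|\nabla f|^2$ (Brascamp and Lieb, 1976). Applying this to exponential tilts shows that $\langle a,u\rangle$ is sub-Gaussian about its mean, with variance parameter $\sigma^2|a|^2$.
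- Marginals of log-concave functions are log-concave (Prékopa, 1973).

Fix a real $x$ with $\|x\|\le c_0$, and write $\hat u=U(x)$. For a small constant $\rho$, let $Q_T$ be the probability measure proportional to $e^{-V/T}$ on $\{\|u-\hat u\|\le2\rho\}$. We choose $c_0$ and $\rho$ so that (A.4) and (A.6) hold on this set. Define the cutoff

$$
\chi(u)=\min\{1,\ (2-\|u-\hat u\|/\rho)_+\}.
$$

Almost everywhere, $\nabla\chi$ is either zero or one of the vectors $\pm a_j/\rho$.

**Lemma A.3.** *For $T=1,\dots,k$, the measure $\mathbb P_T$ exists and $\mathbb E_TV^2\lesssim p^2$. The set $\{\|u-\hat u\|>\rho\}$ has negligible mass under both $Q_T$ and $\mathbb P_T$.*

*Proof.* **Step 1: the restricted measure.** Let $0<T\le k$, and let $\mu_T$ be the mean of $u-\hat u$ under $Q_T$. By (A.4),

$$
Q_T(\|u-\hat u-\mu_T\|>t)\le2N\exp\{-t^2/(4T\varkappa^2)\}.
$$

Hence $\mathbb E_{Q_T}\|u-\hat u\|^2\le2\|\mu_T\|^2+C\eta^2$.

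Suppose that $\|\mu_T\|\le\rho/2$. Then $\delta=Q_T(\|u-\hat u\|>\rho)$ is negligible, because $\varkappa^{-2}=\eta^{-2}\log(nN)$. Integration by parts gives $\mathbb E_{Q_T}[\chi\nabla_uV]=T\,\mathbb E_{Q_T}\nabla\chi$. Hence $\|\mathbb E_{Q_T}\nabla_uV\|\lesssim\delta$. On the other hand,

$$
\nabla_uV=\nabla^2K(\hat u)(u-\hat u)+O(\|u-\hat u\|^2).
$$

It follows that

$$
\|\mu_T\|\le C_0\|\mu_T\|^2+C(\eta^2+\delta),
$$

where $C_0$ does not depend on $\rho$. If $\rho\le1/C_0$ and $\eta$ is small, this forces $\|\mu_T\|\le\rho/4$.

Thus $\|\mu_T\|$ never lies in $(\rho/4,\rho/2]$. It is continuous in $T$ and tends to zero as $T\to0$. So $\|\mu_T\|\le\rho/4$ for all $T\le k$, and $\delta$ is negligible.

**Step 2: a crude global bound.** On the sphere $\|u-\hat u\|=\rho$, (A.1) and (A.4) give $V\ge\rho^2/(4\varkappa^2)\ge\rho$. By convexity, $V\ge\|u-\hat u\|$ outside this sphere. Hence $\mathbb P_T$ exists.

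Convexity also gives $V(x,\hat u+2h)\ge2V(x,\hat u+h)$. A change of variables then yields $\mathbb E_Te^{V/(2T)}\le2^p$. This proves the moment bound. Since $p\le n$, it also gives

$$
\mathbb P_T(\|u-\hat u\|>4Tn)\le e^{-n},\qquad T=1,\dots,k .
$$

**Step 3: the intermediate region.** The function $J(t)=\mathbb P_T(\|u-\hat u\|\le t)$ is log-concave by Prékopa's theorem. By Step 1, $J(2\rho)/J(\rho)=(1-\delta)^{-1}$. Therefore

$$
J(4Tn)\le J(\rho)\,(1-\delta)^{-4Tn/\rho}.
$$

Together with Step 2, this gives $1-J(\rho)\lesssim e^{-n}+n\delta$. ∎

### A.4 Variance of polynomials of the score

**Lemma A.4.** *Let $f$ be a function of $x$, real at real points, with $[f]\lesssim M$. For each fixed $l\ge1$,*

$$
\operatorname{Var}f_l(\xi)\lesssim nM^2\eta^{2l-2}.
$$

*Proof.* Write $P=f_l$, and let $\xi'$ be an independent copy of $\xi$. Put $\mathcal J(s,t)=K(s+t)-K(s)-K(t)$. Near zero,

$$
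\mathbb Ee^{\langle s+t,\xi\rangle}=e^{\mathcal J(s,t)}\,\mathbb Ee^{\langle s,\xi\rangle+\langle t,\xi'\rangle}.
$$

Apply $P(\partial_s)P(\partial_t)$ at $s=t=0$. This gives the finite sum

$$
\operatorname{Var}P(\xi)=\sum_{q\ge1}\frac1{q!}\,\mathbb E\bigl[\mathcal J(\partial_y,\partial_{y'})^qP(y)P(y')\bigr]_{y=\xi,\ y'=\xi'} ,
$$

where $\mathcal J$ stands for its Taylor series.

Each Taylor term of $\mathcal J(s,t)$ is a constant times $K^{(j)}(0)[h_1,\dots,h_j]$, with $h_1=s$, $h_2=t$ and the other $h_i\in\{s,t\}$. Let $\gamma_1,\gamma_3,\dots,\gamma_j$ be independent standard normal vectors. Let $\mathsf M$ be the symmetric matrix $K^{(j)}(0)[\cdot,\cdot,\gamma_3,\dots,\gamma_j]$. Then

$$
K^{(j)}(0)[h_1,\dots,h_j]=\mathbb E\Bigl[\langle h_1,\mathsf Mh_2\rangle\prod_{i\ge3}\langle\gamma_i,h_i\rangle\Bigr],
\qquad \|\mathsf M\|\lesssim\prod_{i\ge3}\|\gamma_i\| .
$$

Use this representation in each of the $q$ factors, with independent Gaussian vectors. In all factors but one, also substitute

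$$
\langle h_1,\mathsf Mh_2\rangle=\mathbb E_{\gamma_1}\langle h_1,\gamma_1\rangle\langle\mathsf M\gamma_1,h_2\rangle .
$$

The variance becomes a sum of $O(1)$ terms. Up to a constant, each has the form

$$
\mathbb E\bigl\langle\nabla\partial_{w_1}\cdots\partial_{w_a}P(\xi),\ \mathsf M\,\nabla\partial_{w'_1}\cdots\partial_{w'_b}P(\xi')\bigr\rangle,\qquad a,b\le l-1 .
$$

In every fixed $L^r$, the norms of the random directions are $O(\eta)$ and $\|\mathsf M\|$ is $O(1)$. By (A.3) and polarization,

$$
\|\nabla\partial_{w_1}\cdots\partial_{w_a}P(y)\|\lesssim M\|y\|^{l-1-a}\prod_i\|w_i\| .
$$

Now (A.1), Lemma A.1 and Hölder's inequality bound each term by $CnM^2\eta^{2l-2}$. ∎

## Appendix B. Proofs of the main results

### Proof of Proposition 2.1

Existence was shown in Sections A.1 and A.3. Let $f=\mathcal A^lV$ with $l\le k+1$. Integrate the divergence of $\chi v_fe^{-V/T}$ and use (A.5). This gives

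$$
\mathbb E_T[\chi f]=f^\circ(x)\,\mathbb E_T\chi+T\,\mathbb E_T[\chi\mathcal Af]+T\,\mathbb E_T\langle\nabla\chi,v_f\rangle .
$$

By Lemma A.3, the last term, $1-\mathbb E_T\chi$ and $\mathbb E_T[(1-\chi)V]$ are negligible. Iterate the identity, starting from $f=V$, for which $V^\circ=0$. Up to a negligible error,

$$
\mathbb E_TV=\sum_{l=0}^kT^{l+1}B_l(x)+T^{k+2}\,\mathbb E_T[\chi\mathcal A^{k+2}V].
$$

Now (A.6) gives (2.4) for $T\ge1$. The case $T=0$ holds by definition.

For (2.5) we may work under $Q_1$, which is negligibly far from $\mathbb P_1$ in total variation. The mean $\bar V$ of $V$ under $Q_1$ differs negligibly from $b(1)$. In the rest of this proof, expectations refer to $Q_1$.

Let $\sigma^2=p/2$ and $W=(V-\bar V)/\sigma$. Let $\varphi$ be Lipschitz with $|\varphi|\le1$ and $|\varphi'|\le1$. Integrate the divergence of $\chi\varphi(W)v_Ve^{-V}$, and use $\langle v_V,\nabla_uV\rangle=V$. Up to a negligible error,

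$$
\mathbb E[(V-\mathcal AV)\varphi(W)]=\sigma^{-1}\mathbb E[V\varphi'(W)].
$$

Taking $\varphi\equiv1$ shows that $\mathbb E\mathcal AV-\bar V$ is negligible. For general $\varphi$ we obtain

$$
\bigl|\mathbb E[W\varphi(W)-\varphi'(W)]\bigr|\le\frac{\mathbb E|\mathcal AV-\bar V|}{\sigma}+\frac{\mathbb E|V-\sigma^2|}{\sigma^2}+O(n^{-1}). \tag{B.1}
$$

By (A.1) and (A.6), $|\nabla_u\mathcal AV|^2\lesssim n\eta^4=p\varepsilon^2$. By (A.4), $|\nabla_uV|^2\lesssim V$. The Brascamp–Lieb inequality therefore gives

$$
\operatorname{Var}\mathcal AV\lesssim p\varepsilon^2,\qquad \operatorname{Var}V\lesssim p .
$$

Also, $\bar V=\sigma^2+O(p\eta^2)$ by (2.4). So the right side of (B.1) is $O(\varepsilon+p^{-1/2})$.

The bounded solution of Stein's equation $\varphi'(w)-w\varphi(w)=\mathbf 1(w\le t)-\Phi(t)$ satisfies $|\varphi|\le1$ and $|\varphi'|\le1$ (Chen, Goldstein and Shao, 2011, Lemma 2.3). This proves (2.5). ∎

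### Proof of Theorem 2.2

We first prove, for any $G$, any fixed $k\ge1$ and $d=2k+5$, that

$$
\mathbb E\,\mathsf T_d\Bigl(K^*+\sum_{l=0}^k(-1)^lB_l\Bigr)(\xi)=p+O(p\,\eta^{2k+2}). \tag{B.2}
$$

The idea is to find a probability measure on $\mathbb C^{2p}$ that obeys the integration by parts formula of the posterior, with $T=-1$. It uses the complex Gaussian calculus of Bargmann (1961).

**Step 1: the measure.** Let $Z=(\gamma'+i\gamma'')/\sqrt2$, where $\gamma'$ and $\gamma''$ are standard normal, independent of each other and of $\xi$. Put

$$
w=(\xi+Z,\ \bar Z),\qquad \mathcal Nf=\mathbb E\,(\mathsf T_df)(w).
$$

By Lemma A.1, $\mathbb E\|w\|^l\lesssim\eta^l$ for each fixed $l$. For a polynomial $P(x,u)$ and a multi-index $\nu$, Gaussian integration by parts gives

$$
\mathbb E[Z_jP(w)]=\mathbb E\,\partial_{u_j}P(w),\qquad
\mathbb E[\bar Z^\nu P(w)]=\mathbb E\,\partial_x^\nu P(w). \tag{B.3}
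$$

In particular, $\mathcal Nf=\mathbb E\,\mathsf T_df(\xi)$ if $f$ depends only on $x$, and $\mathcal Nf=f(0)$ if $f$ depends only on $u$.

**Step 2: an exact identity.** Near $t=0$,

$$
\mathbb E[\xi_je^{\langle t,\xi\rangle}]=\partial_jK(t)\,\mathbb Ee^{\langle t,\xi\rangle}.
$$

Let $R$ be a polynomial of degree at most $d$, and apply $R(\partial_t)$ at zero. This gives

$$
\mathbb E[\xi_jR(\xi)]=\mathbb E\bigl[(\mathsf T_d\partial_jK)(\partial)\,R(\xi)\bigr].
$$

Use this conditionally on $Z$, and then use the second formula in (B.3). For every polynomial vector field $P$ of degree at most $d$, we get

$$
\mathbb E\langle\xi,P(w)\rangle=\mathbb E\langle\mathsf T_d\nabla K(\bar Z),P(w)\rangle .
$$

Together with the first formula in (B.3), this yields

$$
\mathbb E\bigl\langle\mathsf T_d\nabla K(\bar Z)-(\xi+Z),\ P(w)\bigr\rangle=-\,\mathbb E\operatorname{div}_uP(w). \tag{B.4}
$$

**Step 3: truncation.** Let $[f]\lesssim1$, and take $P=\mathsf T_{d-1}v_f$ in (B.4).

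The polynomial $\langle\mathsf T_d\nabla K(u)-x,P\rangle$ differs from $\mathsf T_d\langle\nabla K(u)-x,v_f\rangle$ by $O(1)$ scalar products of homogeneous terms. Each has total degree $l$ between $d+1$ and $2d-1$. By Cauchy's estimates and (A.1), each is $O(n\|w\|^l)$. Their total expectation is therefore $O(n\eta^{d+1})$.

Next, $\operatorname{div}_uP=\mathsf T_{d-2}\mathcal Af$. Since $|\mathcal Af|\lesssim p$, the expectation of this polynomial differs from $\mathcal N\mathcal Af$ by $O(p\eta^{d-1})=O(n\eta^{d+1})$.

By (A.2), $n\eta^{d+1}\le p\eta^{2k+2}$. So (A.5) and (B.4) give

$$
\mathcal Nf=\mathbb E\,\mathsf T_df^\circ(\xi)-\mathcal N\mathcal Af+O(p\,\eta^{2k+2}). \tag{B.5}
$$

**Step 4: iteration.** Apply (B.5) to $f=V,\mathcal AV,\dots,\mathcal A^{k+1}V$. By (A.6) and Cauchy's estimates, $|\mathcal N\mathcal A^{k+2}V|\lesssim p\eta^{2k+2}$. Hence

$$
\mathcal NV=-\sum_{l=0}^k(-1)^l\,\mathbb E\,\mathsf T_dB_l(\xi)+O(p\,\eta^{2k+2}).
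$$

We can also compute $\mathcal NV$ directly from $V=K(u)-\langle x,u\rangle+K^*(x)$. By Step 1 and $\mathbb E\langle\xi+Z,\bar Z\rangle=p$,

$$
\mathcal NV=-p+\mathbb E\,\mathsf T_dK^*(\xi).
$$

Comparing the two expressions proves (B.2).

**Step 5: conclusion.** Let $G=0$, so that $x=\xi$, and take $k=m$. Write $\mathcal F=K^*+\sum_{l\le m}(-1)^lB_l$. Interpolation is exact on polynomials of degree $m$. So (2.4) gives, on $\Omega$,

$$
V(\theta^*)+\hat b_m=\mathcal F(\xi)+O(p\eta^{2m+2}).
$$

By (A.3) and Lemma A.1,

$$
\mathbb E\bigl[|\mathcal F-\mathsf T_d\mathcal F|(\xi)\,\mathbf 1_\Omega\bigr]\lesssim n\eta^{d+1}\le p\eta^{2m+2}.
$$

The probability of $\Omega^c$ is negligible. By the Cauchy–Schwarz inequality, so is $\mathbb E[|\mathsf T_d\mathcal F(\xi)|\mathbf 1_{\Omega^c}]$. The theorem now follows from (B.2). ∎

### Proof of Theorem 2.3

We may assume that $\omega$ is small, since otherwise the bound is trivial. Put $k=m+1$, $d=2k+5$ and $\sigma=\sqrt{p/2}$. We work on the event

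$$
\Omega'=\{\|\xi_0\|\le3\eta,\ \|\zeta\|\le3\eta\}.
$$

By Lemma A.1, $\Omega'\subset\Omega$ and $\mathbb P(\Omega')\ge1-4n^{-2}$.

**Step 1: the coverage event.** By (2.1), $\theta^*\in\mathcal C_m$ if and only if

$$
K^*(x)+\hat b_m-p\le r_\alpha-b(1).
$$

By (2.5), the right side equals $\sigma\{z_\alpha+O(\omega)\}$.

The polynomial that interpolates $T^k$ at $0,\dots,m$ is $T^k-T(T-1)\cdots(T-m)$. Its value at $-1$ is $(-1)^k(1-k!)$. Thus (2.4) gives

$$
K^*(x)+\hat b_m=\mathcal F(x)+O(p\eta^{2k+2}),
$$

where now

$$
\mathcal F=K^*+\sum_{l=0}^k(-1)^lB_l-(-1)^kk!\,B_k .
$$

Write $\mathcal F(y)=\frac12\langle y,y\rangle+\mathcal R(y)$. By (A.6) and $U(y)=y+O(\|y\|^2)$, on a ball of constant radius we have

$$
\|\nabla\mathcal R(y)\|\lesssim\|y\|^2+\eta^4,\qquad \|\nabla^2\mathcal F(y)\|\lesssim1 .
$$

**Step 2: the prior.** On $\Omega'$, for $h=-g$ and for $h=\zeta$,

$$
\mathcal F(\xi_0+h)-\mathcal F(\xi_0)=\langle\xi_0+\nabla\mathcal R(\xi_0),h\rangle+O(|h|^2),
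\qquad |\nabla\mathcal R(\xi_0)|\lesssim\varepsilon\sqrt p .
$$

The vectors $\xi_0$ and $\zeta$ are independent, and both have covariance at most $I$. Moreover, $\mathbb E|\zeta|^2=t_G$ and $\mathbb E|\zeta|^4\le3t_G^2$.

The $L^2$ norm of the difference on $\Omega'$ is therefore $O(|g|+\varepsilon\sqrt p\,|g|+|g|^2)$ for $h=-g$. For $h=\zeta$ it is $O(\sqrt{t_G}+\varepsilon\sqrt p+t_G)$. Hence

$$
\mathbb E\bigl[\{\mathcal F(x)-\mathcal F(\xi)\}^2\,\mathbf 1_{\Omega'}\bigr]\lesssim p\,\omega^2 . \tag{B.6}
$$

**Step 3: mean and fluctuation.** On $\Omega'$, (A.3) gives $\mathcal F(\xi)=\mathsf T_d\mathcal F(\xi)+O(p\eta^{2k+2})$.

The linear Taylor term of $B_k$ has mean zero at $\xi$. By (2.3) and Cauchy's estimates, the higher terms contribute $O(p\eta^{2k+2})$. So $\mathbb E\,\mathsf T_dB_k(\xi)=\beta_k+O(p\eta^{2k+2})$, and (B.2) gives

$$
\mathbb E\,\mathsf T_d\mathcal F(\xi)=p-(-1)^kk!\,\beta_k+O(p\eta^{2k+2}).
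$$

The polynomial $\mathsf T_d\mathcal R$ consists of a constant, the Taylor terms of $K^*$ of degree at least three, and the Taylor terms of the $B_l$ with $l\ge1$. Lemma A.4 and (A.6) therefore give

$$
\operatorname{Var}\mathsf T_d\mathcal R(\xi)\lesssim n\eta^4=p\varepsilon^2 .
$$

Combine these facts with (B.6) and $\mathbb E|\xi|^2=p$. On $\Omega'$,

$$
\frac{K^*(x)+\hat b_m-p}{\sigma}
=\frac{|\xi|^2-p}{\sqrt{2p}}-\frac{(-1)^kk!\,\beta_k}{\sigma}+O(\sqrt p\,\eta^{2k+2})+Y,
$$

where the $O$-term has a deterministic bound and $\mathbb E[Y^2\mathbf 1_{\Omega'}]\lesssim\omega^2$.

**Step 4: conclusion.** By Chebyshev's inequality, $|Y|\le\omega^{2/3}$ on $\Omega'$ outside an event of probability $O(\omega^{2/3})$. By the Berry–Esseen theorem for $\chi^2_p$, the law of $(|\xi|^2-p)/\sqrt{2p}$ is within $\Delta+Cp^{-1/2}$ of $\Phi$ in Kolmogorov distance.

Up to an error $O(\omega^{2/3}+\Delta)$, the coverage thus lies between the two values

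$$
\Phi\bigl(z_\alpha+(-1)^kk!\,\beta_k/\sigma\pm C\sqrt p\,\eta^{2k+2}\bigr).
$$

The existence of $s$ follows from the continuity of $\Phi$. ∎

### Proof of Theorem 3.1

First let $G=0$. Below, $C_1$ is a large constant and the argument of $\phi$ is written as $\theta^*+\theta$. In the log-density model, put $f=\langle\bar\Psi,\theta\rangle$. Wherever $\mathbb Ee^{f(X_1)}$ is finite and nonzero,

$$
\nabla\phi(\theta^*+\theta)-\nabla\phi(\theta^*)=n\,\mathbb E[\bar\Psi(X_1)\varrho(X_1)],\qquad \varrho=e^f/\mathbb Ee^{f(X_1)}. \tag{B.7}
$$

**Condition (Ψu).** Let $v_1,\dots,v_N$ be a $1/2$-net of the real unit sphere with $N\le5^p$. Take $\lambda_j=C_1n^{-1/2}Dv_j$. On $\mathbb C^p$,

$$
C_1|D\theta|/3\le\sqrt n\,\|\theta\|_\infty\le C_1|D\theta| .
$$

So (D) holds with $\varkappa=C_1n^{-1/2}$.

If $\|\theta\|_\infty<1$, then $\mathbb E|f(X_1)|^2\le9/C_1^2$. For large $C_1$, condition (Ψu) gives $|\mathbb Ee^{f(X_1)}-1|\le1/2$ and $\mathbb E|\varrho(X_1)|^2\lesssim1$. Hence $\phi$ is holomorphic on this ball. The coordinates of $\sqrt nD^{-1}\bar\Psi(X_1)$ are orthonormal, so Bessel's inequality and (B.7) give (ϕ). Their fourth moments are bounded, so $\mu_4\lesssim p^2/n$.

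**Spline projections.** Let $\nu$ be a measure that gives mass $O(1/p)$ to each cell, and whose $L^2$ norm is uniformly equivalent to the Lebesgue one on the spline space. Every spline then satisfies $\sup|f|^2\lesssim p\int|f|^2d\nu$.

We also need that the orthogonal projection onto the splines in $L^2(\nu)$ is bounded in the supremum norm. The argument is that of Demko (1977). Let $\mathsf G$ be the Gram matrix in $L^2(\nu)$ of the B-splines $\psi_j$, normalized in Lebesgue $L^2$. Then $cI\le\mathsf G\le CI$, and

$$
\mathsf G^{-1}=C^{-1}\sum_{l\ge0}(I-\mathsf G/C)^l .
$$

The $l$-th term has spectral norm at most $(1-c/C)^l$ and has $O((l+1)^d)$ nonzero entries in each row. So $\mathsf G^{-1}$ has bounded absolute row sums. The claim follows from $\int|\psi_j|\,d\nu\lesssim p^{-1/2}$ and $\sum_j|\psi_j|\lesssim\sqrt p$.

Taking for $\nu$ the design measure with weights $h''(\langle\Psi_i,\theta^*\rangle)/n$ proves the statement made after (Λ).

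**Condition (Spl).** Choose a bounded number of points $y_j$ in each cell that determine the polynomial pieces, and take $\lambda_j=C_1\bar\Psi(y_j)$. For large $C_1$ we have $\sup|f|\le\|\theta\|_\infty/2$. So (D) holds with $N\lesssim p$ and $\varkappa^2\lesssim p/n$.

If $\|\theta\|_\infty<1$, then $|\mathbb Ee^{f(X_1)}-1|\le e^{1/2}-1<1$. Hence $\phi$ is holomorphic and $\varrho$ is bounded. Multiplying (B.7) by $F^{-1}$ gives the coefficient vector of the projection of $\varrho-1$ onto the splines, in $L^2$ of the true law. This projection is bounded, which gives (ϕ). Each summand of the score has squared norm $O(p/n)$, so $\mu_4\lesssim p^2/n$.

**Condition (Λ).** Take $\lambda_i=C_1\Psi_i$. The function $h$ is holomorphic near the given compact interval, and $h''\asymp1$ on that interval. For large $C_1$, condition (D) holds with $N=n$ and $\varkappa^2\lesssim p/n$. If $\|\theta\|_\infty<1$, then

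$$
\bigl|\langle\Psi_j,F^{-1}\{\nabla\phi(\theta^*+\theta)-\nabla\phi(\theta^*)\}\rangle\bigr|\lesssim\sum_i|\langle\Psi_j,F^{-1}\Psi_i\rangle|\lesssim1 .
$$

This gives (ϕ). The centered responses have bounded fourth moments, so $\mu_4\lesssim p^2/n$.

**Gaussian priors.** In all three cases $\varkappa\sqrt n\lesssim\sqrt p$. If $G^2\le cp^{-1/2}F$ with $c$ small, then

$$
\|F^{-1}G^2\theta\|_\infty\le\varkappa\,|F^{-1/2}G^2\theta|\le c\,p^{-1/2}\varkappa\sqrt n\,\|\theta\|_\infty\le\tfrac12\|\theta\|_\infty .
$$

Since $D^{-2}=(I+F^{-1}G^2)^{-1}F^{-1}$, condition (ϕ) holds with $2A+1$ in place of $A$. Condition (D) holds with $2n$ in place of $n$, and $\mu_4$ does not increase.

The bound on $\Delta$ follows from (2.2). In the stated ranges of $p$ we have $\omega\to0$, so the limits follow from Corollary 2.4. ∎

### Proof of Theorem 3.2

In all three models, $\omega\to0$ and $\Delta\to0$ by Theorem 3.1. With $k=m+1$,

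$$
\sqrt p\,\eta^{2k+2}\lesssim\frac{p^{k+1/2}}{n^k}\cdot\frac{p\,(\log n)^{k+1}}{n}=o\Bigl(\frac{p^{k+1/2}}{n^k}\Bigr).
$$

By Theorem 2.3, it remains to compute $\beta_k$. The operator $\mathcal A$ differentiates only in $u$, so we may set $x=0$. Then $V=K$.

**The scale mixture model.** Let $\psi(y)=\log\mathbb Ee^{yW}$. In both cases $\psi'(0)=1$, and $K(u)=n\psi(y)$ with $y=|u|^2/(2n)$. If $f$ is a function of $y$, then $v_f$ is parallel to $u$, and (A.5) determines it:

$$
v_f=\frac{\mathcal Sf}{2n}\,u,\qquad \mathcal Sf=\frac{f(y)-f(0)}{t},\qquad t=y\psi'(y).
$$

Taking the divergence gives

$$
\mathcal Af=\frac p{2n}\Bigl\{\mathcal Sf+\frac2p\,y\,(\mathcal Sf)'\Bigr\}.
$$

The operator $\mathcal S$ does not depend on $p$ or $n$, and it shifts the coefficients of a power series in $t$. Let $q_j$ be the coefficient of $t^j$ when $\psi$ is expanded in $t$. Then

$$
\beta_k=n\Bigl(\frac p{2n}\Bigr)^{k+1}\{q_{k+1}+O(1/p)\}.
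$$

In case (i), $\psi(y)=e^y-1$ and $t=ye^y$. Lagrange inversion gives $q_{k+1}=(-k)^k/(k+1)!$. The shift in Theorem 2.3 is therefore asymptotic to

$$
\frac{k^k}{k+1}\,\frac{(p/2)^{k+1/2}}{n^k}.
$$

For case (ii), let $c_2$ and $c_3$ be the second and third cumulants of $W$. Inverting $t=y+c_2y^2+c_3y^3/2+\cdots$ gives $q_3=c_2^2-c_3/3$. Here $c_2=1/16$ and $c_3=1/64$, so $q_3=-1/768$. The shift is asymptotic to $-(p/2)^{5/2}/(384\,n^2)$.

**Poisson regression.** With $\nu=n/p$,

$$
K(u)=\nu\sum_{j=1}^p\{\cosh(u_j/\sqrt\nu)-1\}.
$$

The operator $\mathcal A$ acts separately on the coordinates of an additive function. So $\beta_2$ equals $p\nu^{-2}$ times its value for $p=\nu=1$.

In that case $\mathcal Af=\{(f-f(0))/\sinh u\}'$. With $t=\tanh(u/2)$, we find

$$
\mathcal AV=\tfrac12(1-t^2),\qquad
\mathcal A^2V=-\tfrac18(1-t^2)(1-3t^2),\qquad
\mathcal A^3V\big|_{u=0}=\tfrac18 .
$$

Thus $\beta_2=p^3/(8n^2)$, and the shift is asymptotic to $\sqrt2\,p^{5/2}/(4n^2)$. ∎
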